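\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[neveradjust]{paralist}
\usepackage{hyperref}
\parskip\medskipamount

\theoremstyle{plain}
\newtheorem{thm1}{Theorem}
\newtheorem{cor1}[thm1]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}\def\HH{\mathbb{H}}\def\FF{\mathbb{F}}
\def\bG{\mathbf{G}}\def\bA{\mathbf{A}}\def\bP{\mathbf{P}}\def\bM{\mathbf{M}}
\def\bN{\mathbf{N}}\def\bU{\mathbf{U}}\def\bS{\mathbf{S}}\def\bT{\mathbf{T}}
\def\fg{\mathfrak{g}}\def\cO{\mathcal{O}}\def\cL{\mathcal{L}}
\def\sA{\mathsf{A}}\def\sD{\mathsf{D}}\def\sE{\mathsf{E}}
\def\SL{\mathsf{SL}}\def\PGL{\mathsf{PGL}}\def\PU{\mathsf{PU}}
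\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator\Opp{\mathsf{Opp}}
\DeclareMathOperator\End{\mathsf{End}}

\title{Opposition in spherical buildings and invariable generation of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A group is called \textit{invariably generated} if no proper subgroup meets all of its conjugacy classes. Kantor, Lubotzky and Shalev asked whether arithmetic groups of higher rank have this property. We give a negative answer for all lattices in $\PGL_m(\CC)$, $\PGL_m(\HH)$ and $\PU(r,s)$, and for all lattices in simply laced simple groups over non-archimedean local fields other than $\QQ_p$. This settles the question for $\SL_m(\cO)$, where $\cO$ is any ring of $S$-integers with finitely many units other than $\ZZ$. The case $\cO=\ZZ$ remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

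By a theorem of Jordan, a finite group acting transitively on at least two points has an element without fixed points. A group, finite or not, is \textit{invariably generated} if the same holds for all of its transitive actions, or equivalently if no proper subgroup meets every conjugacy class. The notion goes back to Wiegold~\cite{Wie}, who showed that non-abelian free groups do not have the property. For linear groups the basic result is due to Kantor, Lubotzky and Shalev~\cite{KLS}: a finitely generated linear group is virtually solvable precisely when it has a \emph{finite} subset that still generates after its members are replaced by arbitrary conjugates. Much less is known when all conjugacy classes may be used. The problem raised in~\cite{KLS} is whether arithmetic groups of higher rank, such as $\SL_m(\ZZ)$ with $m\geq 3$, are invariably generated. Finite quotients offer no obstruction.

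Gelander~\cite{Gel} proved that non-elementary convergence groups, and hence lattices of rank one, are not invariably generated, and Bestvina and Fujiwara~\cite{BF} proved this for acylindrically hyperbolic groups. In higher rank, Gelander and Meiri~\cite{GM} found certain arithmetic groups that have the congruence subgroup property and are not invariably generated. To our knowledge, no earlier result covers $\SL_m$ over a ring of integers when $m\geq 3$.

In this paper we answer the question for all lattices in several families of groups of unbounded rank, and for torsion free lattices of every Killing--Cartan type. We do not answer it for $\SL_m(\ZZ)$, and Remark~\ref{rem:Z} shows where our argument fails for that group.

We first fix some conventions. Throughout, $k$ is either $\RR$ or a non-archimedean local field of residue characteristic $p$. Complex groups are regarded as real groups. We let $\bG$ be a connected, adjoint, $k$-simple and $k$-isotropic group, absolutely simple if $k\neq\RR$, and we put $G=\bG(k)$. For non-archimedean $k$, the condition $k\neq\QQ_p$ means that $k$ has characteristic $p$ or is a proper finite extension of~$\QQ_p$.

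\begin{thm1}\label{thm:all}
No lattice in any of the following groups is invariably generated.
\begin{compactenum}[$(i)$]
\item $\PGL_m(\CC)$ and $\PGL_m(\HH)$ with $m\geq 2$, and $\PU(r,s)$ with $r,s\geq 1$.
\item $\bG(k)$, where $k\neq\QQ_p$ is non-archimedean and $\bG$ is any isotropic form of type $\sA_n$, $\sD_n$, $\sE_6$, $\sE_7$ or $\sE_8$.
\end{compactenum}
\end{thm1}

The rings of $S$-integers in global fields that have finitely many units are $\ZZ$, the imaginary quadratic rings of integers, and the rings of functions with a single place at infinity. Theorem~\ref{thm:all} deals with all of them but the first.

\begin{cor1}\label{cor:SL}
Let $\cO\neq\ZZ$ be a ring of $S$-integers with finitely many units, for example $\ZZ[i]$ or $\FF_q[t]$. Then $\SL_m(\cO)$ is not invariably generated for any $m\geq 2$.
\end{cor1}

Without torsion the restriction on the type disappears. For real groups we use the following condition on the restricted root system.
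\begin{quote}
(E)\quad Every root that is neither proportional nor orthogonal to the highest root has even multiplicity.
\end{quote}
By the tables of multiplicities, (E) holds in real rank one, for every complex group, and for the adjoint forms of $\SL_m(\HH)$, $\mathsf{SU}(r,s)$, $\mathsf{Sp}(r,s)$, $\mathsf{SO}^*(2m)$, $\mathsf{SO}(2,2m)$, $\sE_{6(-26)}$, $\sE_{6(-14)}$ and $\sE_{7(-25)}$.

\begin{thm1}\label{thm:tf}
A torsion free lattice $\Gamma$ in $G$ is not invariably generated if either
\begin{compactenum}[$(i)$]
\item $k\neq\QQ_p$ is non-archimedean; or
\item $k=\RR$, condition $\mathrm{(E)}$ holds, and $\Gamma$ is cocompact.
\end{compactenum}
\end{thm1}

No novelty is claimed for rank one, or for groups already treated in~\cite{GM}. Both theorems follow from a stronger statement, in which the given elements are not replaced by powers.

\begin{thm1}\label{thm:free}
Let $\Gamma$ be as in Theorem~\ref{thm:all} or Theorem~\ref{thm:tf}, and let $h_0,h_1,h_2,\ldots$ be any sequence of nontrivial elements of $\Gamma$. There exist $\gamma_i\in\Gamma$ such that the groups $\<\gamma_ih_i\gamma_i^{-1}\>$ generate their free product.
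\end{thm1}

In particular, each lattice in Theorem~\ref{thm:tf} has a free subgroup meeting every conjugacy class. In case~$(ii)$ the associated compact locally symmetric manifold therefore has an infinite cover, with free fundamental group, to which every closed geodesic lifts as a closed geodesic.

The strategy of putting a conjugate of every element into one free product is that of~\cite{Wie,Gel,GM}. In higher rank the difficulty is to find a single space on which all elements, with all their powers, can play ping-pong. Chambers of the spherical building will not do, since there are \textit{domestic} elements, which map no chamber to an opposite. Moreover, a lattice has many elements that are not proximal on any given flag variety.

Our solution comes from the theory of domestic automorphisms, specifically from the work of Neyt, Parkinson, Van Maldeghem and Victoor~\cite{NPVV} on type $\sE_7$. There the \emph{polar} node, the one attached to the highest root, is encircled in every nonempty opposition diagram (see also~\cite{PVM}). An automorphism is analysed in \cite[\S8]{NPVV} by separating its action on a residue from a calculation in the rank one subgroups of highest roots. We apply this idea to the limits of the normalised powers of an element. One calculation with the highest root (Lemma~\ref{lem:key}) shows that each such limit maps some simplex of polar type to an opposite. It remains to find one simplex that serves for all limits at once. Over non-archimedean fields there are too few limits to prevent this, and over $\RR$ a parity argument in a residue provides the simplex.

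The relevance of the big Bruhat cell to ping-pong with a prescribed element was observed by Poznansky~\cite{Poz}, and a transversality criterion for finite subgroups was given by Janssens, Temmerman and Thilmany~\cite{JTT}. Domesticity has recently been used in boundary dynamics in~\cite{LLV}. That ping-pong without proximality can be easier over non-archimedean fields than over $\RR$ is seen in~\cite{DKT}.

The paper is organised as follows. Section~\ref{sec:prelim} collects what we need on the polar type. Section~\ref{sec:pingpong} introduces uniformly non-domestic elements and proves that they can be conjugated into a free product. Section~\ref{sec:root} contains the calculation with the highest root, which is applied to non-archimedean groups in Section~\ref{sec:nonarch} and to real groups in Section~\ref{sec:real}. The main theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries on the polar type}\label{sec:prelim}

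We use the structure theory of~\cite{BT}. Bold letters denote algebraic $k$-groups and plain letters their groups of $k$-points. The absolute value of $k$ is extended to an algebraic closure $\bar k$.

\subsection{Points and opposition}

Let $\bA$ be a maximal $k$-split torus of $\bG$, and let $\Phi$ be the relative root system, which is irreducible and possibly not reduced. Fix a positive system, with highest root $\varphi$. Write $\fg_\alpha$ for the root spaces in the Lie algebra $\fg$, put $d=\dim\fg_\varphi$, and let $\bU_{-\varphi}$ be the root group of $-\varphi$. Over $\bar k$ this group is the direct product of the absolute root groups whose roots restrict to $-\varphi$. For $\alpha\in\Phi$ we have $\<\alpha,\varphi^\vee\>\leq 2$, with equality only if $\alpha=\varphi$.

Let $\bP$ be the parabolic subgroup containing the centraliser of $\bA$ whose roots are those with $\<\alpha,\varphi^\vee\>\geq0$. Its type is the \textit{polar type}. The unipotent radical $\bN^-$ of the opposite parabolic is an affine space over $k$, and $\bN^-\bP$ is dense in $\bG$.

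The compact metrisable space $X=G/P$ is the set of simplices of polar type in the building of $G$, and we call its members \textit{points}. Put $o=P$ and $o^-=s_\varphi P$. The points $gP$ and $g'P$ are \textit{opposite} if $g^{-1}g'\in Ps_\varphi P$. This is a symmetric open relation, and the set $\Opp(x)$ of points opposite $x$ is dense in $X$.

\begin{fact}\label{fact:points}
\begin{compactenum}[$(i)$]
\item $G$ is transitive on ordered pairs of opposite points.
\item The points $uo$ with $u\in U_{-\varphi}$ are pairwise opposite.
\item There is $a\in A$ such that, as $n\to+\infty$, we have $a^n\to o$ uniformly on compact subsets of $\Opp(o^-)$, and $a^{-n}\to o^-$ uniformly on compact subsets of $\Opp(o)$.
\end{compactenum}
\end{fact}

Part $(i)$ is immediate from the definition, and $(ii)$ is the Bruhat decomposition in the rank one subgroup attached to $\varphi$. For $(iii)$, evaluate a positive multiple of $\varphi^\vee$ at a scalar of absolute value greater than $1$, and use $\Opp(o^-)=N^-o$.

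Opposition is detected by a matrix coefficient. Let $V=\bigwedge^d\fg$. The weight spaces of weight $d\varphi$ in $V$ and in $V^*$ are lines stabilised by $\bP$. Let $v\in V$ and $f\in V^*$ span them. For $w$ in the Weyl group we have $f(wv)\neq0$ exactly when $w\varphi=-\varphi$. So the Bruhat decomposition gives, for $g,g'\in G$,
\begin{equation}\label{eq:opp}
go\text{ is opposite }g'o\quad\Longleftrightarrow\quad (gf)(g'v)\neq0 .
\end{equation}
In particular $f(uv)\neq0$ for $1\neq u\in U_{-\varphi}$. For a linear operator $L$ on $V\otimes\bar k$, define a regular function on $\bG$ by
$$
F_L(g)=(gf)(Lgv)=f(g^{-1}Lgv).
$$
Multiplying $g$ on the right by an element of $\bP$ multiplies $F_L(g)$ by a nonzero scalar. Hence if $F_L\neq0$ then $F_L$ restricts to a nonzero polynomial on $\bN^-$. Its zero set in $G$ is then nowhere dense.

\subsection{Polar domestic elements}

Call $\theta\in\bG(\bar k)$ \textit{polar domestic} if $F_\theta=0$. For $\theta\in G$ this says that $\theta$ maps no point to an opposite. The polar domestic elements form a Zariski closed set, invariant under conjugation. The semisimple part of an element lies in the closure of its conjugacy class~\cite{St}, and so we have the following.

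\begin{fact}\label{fact:closure}
If $\theta$ is polar domestic, then so is every element in the closure of its conjugacy class, and in particular so is its semisimple part.
\end{fact}

The next proposition can be extracted from the opposition diagrams in~\cite{PVM}. We give a direct proof.

\begin{prop}\label{prop:simplylaced}
In the groups of Theorem~\ref{thm:all}, only the identity is polar domestic.
\end{prop}

\begin{proof}
Suppose first that $G=\PGL_m(D)$ for a finite dimensional division algebra $D$ over $k$. A point is then given by a nonzero vector $e\in D^m$ and a nonzero $D$-linear form $\xi$ with $\xi(e)=0$. It is mapped to an opposite by $\theta$ exactly when $\xi(\theta e)\neq0$ and $\xi(\theta^{-1}e)\neq0$. If $\theta\neq1$, choose $e$ with $\theta e\notin eD$. Then also $\theta^{-1}e\notin eD$, and a suitable $\xi$ exists because the annihilator of $e$ is not the union of two proper subspaces.

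In the remaining cases $\bG$ is absolutely simple and simply laced, and $d=1$. This is clear for $\PU(r,s)$. For non-archimedean $k$ it follows from Tits' classification~\cite{Tits66,Tits79}: in every isotropic simply laced form that is not of inner type $\sA$, the polar nodes of the absolute diagram are distinguished. We may therefore work over $\bar k$, with $\varphi$ the absolute highest root. All roots are conjugate, and $f(x_{-\varphi}(c)v)\neq0$ for $c\neq0$.

Let $t\neq1$ lie in a maximal torus. As $\bG$ is adjoint, we may assume after conjugation that $\varphi(t)\neq1$. Conjugating by $x_{-\varphi}(1)$ gives $x_{-\varphi}(c)t$ with $c\neq0$, so $t$ is not polar domestic. By Fact~\ref{fact:closure}, a polar domestic element $\theta$ is thus unipotent.

Suppose that $\theta\neq1$, and conjugate it into the form $\prod_{\alpha>0}x_\alpha(c_\alpha)$. Let $\beta$ have least height subject to $c_\beta\neq0$. If $\beta$ is not simple, choose a simple root $\alpha$ with $\<\beta,\alpha^\vee\>>0$. Since $c_\alpha=0$, conjugation by $s_\alpha$ preserves the form of $\theta$, and it lowers the least height. So we may assume that $\beta$ is simple. Conjugate by the sum of the other fundamental coweights, evaluated at a parameter tending to $0$. This shows that $x_\beta(c_\beta)$ is in the closure of the class of $\theta$. But it is conjugate to some $x_{-\varphi}(c)$ with $c\neq0$, contradicting Fact~\ref{fact:closure}.
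\end{proof}

\section{Uniformly non-domestic elements and free products}\label{sec:pingpong}

Fix a norm on $V$, and write $\|L\|$ for the operator norm of $L\in\End(V)$.

\begin{defn}
An element $h\in G$ is \textit{uniformly non-domestic at} $go$ if there is $\epsilon>0$ with
$$
|F_{h^n}(g)|\geq\epsilon\|h^n\|\quad\text{for all $n\in\ZZ$ such that $h^n\neq1$.}
$$
It is \textit{uniformly non-domestic} if this holds at some point.
\end{defn}

The latter property is invariant under conjugation in $G$.

\begin{lemma}\label{lem:uniform}
Let $h\in G$.
\begin{compactenum}[$(i)$]
\item The set of points $x$ at which $h$ is uniformly non-domestic is open. For each such $x$ there are a neighbourhood $\Omega$ of $x$ and a compact set $C\subseteq\Opp(x)$ such that $h^n\Omega\subseteq C$ whenever $h^n\neq1$.
\item Suppose that no nontrivial power of $h$ is polar domestic. If $h$ has finite order, or if
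\begin{equation}\label{eq:liminf}
\liminf_{|n|\to\infty}|F_{h^n}(g)|/\|h^n\|>0\quad\text{for some $g\in G$,}
\end{equation}
then $h$ is uniformly non-domestic.
\end{compactenum}
\end{lemma}

\begin{proof}
Given $g$ and $\epsilon$, there is a neighbourhood of $g$, independent of $L$, such that for all $g',g''$ in it,
\begin{equation}\label{eq:perturb}
|F_L(g)|\geq\epsilon\|L\|\quad\Longrightarrow\quad|(g'f)(Lg''v)|\geq\tfrac{\epsilon}{2}\|L\|.
\end{equation}
Taking $g'=g''$ proves openness. Taking $g'=g$, we see that for $g''$ near $g$ all points $h^ng''o$ with $h^n\neq1$ lie in a set of the form $C=\{yo\mid y\in G,\ |(gf)(yv)|\geq\epsilon'\|yv\|\}$ with $\epsilon'>0$. This set is compact, and lies in $\Opp(go)$ by~\eqref{eq:opp}.

For $(ii)$, by~\eqref{eq:perturb} there is a nonempty open subset of $G$ on which the required inequality holds for all but a fixed finite set of nontrivial powers of $h$. We choose a member of this open set outside the finitely many nowhere dense zero sets of the remaining functions~$F_{h^n}$.
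\end{proof}

The following lemma is a form of Selberg's recurrence argument (see \cite[Chapter~V]{Rag}).

\begin{lemma}\label{lem:recurrence}
Let $\Gamma$ be a lattice in $G$. Let $x,y$ be opposite points with neighbourhoods $\Omega_x,\Omega_y$, and let $C_x\subseteq\Opp(x)$ and $C_y\subseteq\Opp(y)$ be compact. Then some $\gamma\in\Gamma$ satisfies $\gamma C_x\subseteq\Omega_y$ and $\gamma^{-1}C_y\subseteq\Omega_x$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:points} we may assume, conjugating $\Gamma$, that $y=o$ and $x=o^-$. Choose a compact symmetric neighbourhood $K$ of $1$ in $G$, and neighbourhoods $\Omega_x',\Omega_y'$ of $x,y$, such that $KC_z\subseteq\Opp(z)$ and $K\Omega_z'\subseteq\Omega_z$ for $z=x,y$. For all large $n$ we have $a^nKC_x\subseteq\Omega_y'$ and $a^{-n}KC_y\subseteq\Omega_x'$. By Poincar\'e recurrence in $G/\Gamma$ there are arbitrarily large $n$ with $a^nK\Gamma\cap K\Gamma\neq\emptyset$. For such $n$ the set $Ka^nK$ meets $\Gamma$, and any $\gamma$ in the intersection will do.
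\end{proof}

\begin{prop}\label{prop:pingpong}
Let $\Gamma$ be a lattice in $G$, and let $h_0,h_1,\ldots$ be nontrivial uniformly non-domestic elements of $\Gamma$. There exist $\gamma_i\in\Gamma$ such that the groups $\<\gamma_ih_i\gamma_i^{-1}\>$ generate their free product.
\end{prop}

\begin{proof}
Choose distinct nontrivial $u_i\in U_{-\varphi}$ converging to $1$, and put $y_i=u_io$. By Fact~\ref{fact:points}$(ii)$, the point $y_i$ is opposite every member of the compact set $\{o\}\cup\{y_j\mid j\neq i\}$. Hence it has a compact neighbourhood $D_i$, not containing $o$, all of whose points are opposite all $y_j$ with $j\neq i$. We take the diameters of the $D_i$ to tend to $0$. Then
$$
E_i=\{o\}\cup\bigcup_{j\neq i}D_j
$$
is a compact subset of $\Opp(y_i)$.

By Lemma~\ref{lem:uniform}$(i)$ and the density of $\Opp(y_i)$, the element $h_i$ is uniformly non-domestic at a point $x_i$ opposite $y_i$. Let $\Omega_i$ and $C_i$ be the sets given by that lemma. Lemma~\ref{lem:recurrence} provides $\gamma_i\in\Gamma$ with $\gamma_iC_i\subseteq D_i$ and $\gamma_i^{-1}E_i\subseteq\Omega_i$. Writing $a_i=\gamma_ih_i\gamma_i^{-1}$, we obtain
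$$
a_i^nE_i\subseteq D_i\quad\text{whenever $a_i^n\neq1$.}
$$
A nonempty reduced word $a_{i_1}^{n_1}\cdots a_{i_r}^{n_r}$ therefore maps $o$ into $D_{i_1}$, and so is not the identity.
\end{proof}

\section{Reduction to the highest root}\label{sec:root}

Call $h\in G$ \textit{expanding} if it has an eigenvalue on $\fg$ of absolute value different from $1$. We fix an expanding element $h$ for this section. The first lemma is standard.

\begin{lemma}\label{lem:levi}
After replacing $h$ by a $G$-conjugate, there is a nonzero dominant $\nu\in X_*(\bA)\otimes\RR$ with the following properties.
\begin{compactenum}[$(i)$]
\item $h$ lies in the standard Levi subgroup $\bM$ with root system $\Phi_M=\{\alpha\in\Phi\mid\<\alpha,\nu\>=0\}$.
\item In any representation of $\bG$, the sum of the $\bA$-weight spaces for the weights $\chi$ with $\<\chi,\nu\>=c$ is stable under $\bM$, and all eigenvalues of $h$ on it have absolute value $\exp(c)$.
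\end{compactenum}
\end{lemma}

\begin{proof}
Some power $s=h_s^N$, $N\geq1$, of the semisimple part of $h$ lies in $G$. (In characteristic $p$, take $N$ divisible by the order of the unipotent part.) Replacing $N$ by a multiple, the Zariski closure of $\<s\>$ is a $k$-torus $\bS$, and $h$ centralises it. The homomorphism $\chi\mapsto N^{-1}\log|\chi(s)|$ on the characters of $\bS$ is Galois invariant. It is therefore given by a real cocharacter $\nu$ of the maximal split subtorus of $\bS$. Conjugate this subtorus into $\bA$ so that $\nu$ is dominant. Then $(i)$ and $(ii)$ hold, and $\nu\neq0$ because $h$ is expanding.
\end{proof}

We call $c$ the \textit{level} of the subspace in $(ii)$. As $\Phi$ is irreducible we have $\<\varphi,\nu\>>0$. The highest and lowest levels of $V$ are $\pm d\<\varphi,\nu\>$. Let $V_+$ and $V_-$ be the corresponding subspaces, and let $\pi_\pm$ be the projections onto them along the other levels. Note that $v\in V_+$ and $f\pi_-=f$. Both $h$ and $h^{-1}$ have spectral radius $\rho=\exp(d\<\varphi,\nu\>)>1$ on $V$.

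A \textit{leading operator} of $h$ is an operator $T\pi_\pm$, where $T$ is an invertible element of the algebra $k[h|_{V_\pm}]$. The limits of normalised powers of $h$ that we meet will all have this form.

\begin{lemma}\label{lem:key}
Let $y\in\bM(\bar k)$ satisfy $y^{-1}hy\in\bP(\bar k)$, and let $1\neq u\in U_{-\varphi}$. Then $F_L(yu)\neq0$ for every leading operator $L$ of $h$. Such an element $y$ exists, and so $F_L\neq0$.
\end{lemma}

\begin{proof}
The vectors $yv$ and $yf$ are eigenvectors of $h$, and $y$ commutes with $\pi_\pm$. The differences $uv-v$ and $uf-f$ are sums of vectors of weights $(d-j)\varphi$ with $j\geq1$, which do not have the highest level. Hence
$$
\pi_+(yuv)=yv\quad\text{and}\quad(yuf)\pi_-=yf .
$$
If $L=T\pi_+$ then $Tyv=b\,yv$ with $b\neq0$, because $T$ is an invertible polynomial in $h|_{V_+}$. Thus $F_L(yu)=b\,(yuf)(yv)=b\,f(u^{-1}v)$. If $L=T\pi_-$ then, for the same reason, $(yuf)L=b\,yf$ with $b\neq0$, and $F_L(yu)=b\,f(uv)$. Both values are nonzero by~\eqref{eq:opp} and Fact~\ref{fact:points}$(ii)$.

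Finally, $h$ lies in a Borel subgroup of $\bM$, and $\bM\cap\bP$ is parabolic in $\bM$. So $y$ exists.
\end{proof}

\begin{lemma}\label{lem:expanding}
No power $h^n$ with $n\neq0$ is polar domestic.
\end{lemma}

\begin{proof}
These powers are again expanding, so it suffices to treat $h$. Its semisimple part is conjugate under $\bM(\bar k)$ to an element $t$ of a maximal torus containing $\bA$. By Lemma~\ref{lem:levi}$(ii)$ we have $|\beta(t)|<1$ for every absolute root $\beta$ restricting to $-\varphi$. So the map $z\mapsto z^{-1}tzt^{-1}$ of $\bU_{-\varphi}(\bar k)$ to itself is onto, and $t$ is conjugate to $ut$ with $1\neq u\in U_{-\varphi}$. Now $F_{ut}(1)$ is a nonzero multiple of $f(uv)$, and Fact~\ref{fact:closure} applies.
\end{proof}

\section{The non-archimedean case}\label{sec:nonarch}

In this section $k\neq\QQ_p$ is non-archimedean, with uniformiser $\varpi$ and residue field of order $q$. We normalise so that $|\varpi|=q^{-1}$ and the unit ball has Haar measure $1$. A ball of radius $r$ in $\bar k$ then meets $k$ in a set of measure at most $r$. Put
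$$
\delta_j=\begin{cases}|p|^j=p^{-j[k:\QQ_p]}&\text{in characteristic $0$,}\\ |\varpi|^{p^j}&\text{in characteristic $p$.}\end{cases}
$$
The hypothesis $k\neq\QQ_p$ is used only to ensure that $p^j\delta_j\to0$.

\begin{lemma}\label{lem:null}
Let $Z\subseteq\ZZ_p$ be $\sigma$-compact, and let $(Q_z)_{z\in Z}$ be nonzero polynomials of bounded degree on $k^\ell$. Suppose there is a constant $C$ such that corresponding coefficients of $Q_z$ and $Q_{z'}$ differ by at most $C\delta_j$ whenever $z\equiv z'\bmod p^j$. Then the union of the zero sets of the $Q_z$ has measure zero.
\end{lemma}

\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial. The subsets of $Z$ on which the degree in the last variable is constant are locally closed in $Z$, and hence $\sigma$-compact. So we may assume that this degree is a constant $D$ and that $Z$ is compact. The union in question is then closed. Apply the induction hypothesis to the leading coefficients with respect to the last variable. For almost every value of the first $\ell-1$ variables, none of these coefficients vanishes.

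By Fubini's theorem we are reduced to $\ell=1$, with all $Q_z$ of degree $D\geq1$. By compactness the leading coefficients are bounded away from $0$, and the roots are bounded. For each $j$ choose a set $Z_j\subseteq Z$ of representatives of the residue classes modulo $p^j$ that meet $Z$. If $Q_z(t)=0$ and $z'\in Z_j$ represents $z$, then $|Q_{z'}(t)|\leq C_1\delta_j$, with $C_1$ independent of $t,z,j$.

In characteristic $p$, it follows that $t$ lies within $C_2\delta_j^{1/D}$ of a root of $Q_{z'}$ in $\bar k$. The union of the zero sets thus has measure at most $C_2Dp^j\delta_j^{1/D}$, which tends to $0$.

In characteristic $0$, each root of $Q_z$ is a simple root of one of its derivatives, and the derivatives form families of the same kind. So it suffices to show, for each $\eta>0$, that
$$
B_\eta=\{t\in k\mid Q_z(t)=0\text{ and }|Q_z'(t)|\geq\eta\text{ for some $z\in Z$}\}
$$
has measure zero. For such $t$ and $z$ we have $|Q_{z'}'(t)|\geq\eta$ once $j$ is large, uniformly in $t$ and $z$. Now $Q_{z'}'/Q_{z'}=\sum_b(t-b)^{-1}$, summed over the roots $b$ of $Q_{z'}$. Hence some root satisfies $|t-b|\leq|Q_{z'}(t)|/|Q_{z'}'(t)|\leq C_1\delta_j/\eta$. So $B_\eta$ has measure at most $C_1Dp^j\delta_j/\eta$, which tends to $0$.
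\end{proof}

\begin{prop}\label{prop:nonarch}
Every expanding element $h\in G$ is uniformly non-domestic.
\end{prop}

\begin{proof}
We use the notation of Section~\ref{sec:root}. Choose $N\geq1$ and $t\in k$ with $|t|=\rho^N$. The operators $T_\pm=t^{-1}h^{\pm N}|_{V_\pm}$ have all eigenvalues of absolute value $1$, so each stabilises a lattice over the ring of integers of $k$. Replacing $(N,t)$ by $(Nj,t^j)$ for a suitable $j$, we may assume that on these lattices $T_\pm\equiv1\bmod p$ in characteristic $0$, and $T_\pm\equiv1\bmod\varpi$ in characteristic $p$.

In the lattice norms we then have $\|T_\pm^{p^j}-1\|\leq\delta_j$. In characteristic $p$ this comes from the identity $T^{p^j}-1=(T-1)^{p^j}$, and in characteristic $0$ from the binomial theorem. Thus $z\mapsto T_\pm^z$ extends continuously to $\ZZ_p$, and $\|T_\pm^z-T_\pm^{z'}\|\leq\delta_j$ for $z\equiv z'\bmod p^j$. The set
$$
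\cL=\{T_\pm^zh^{\pm r}\pi_\pm\mid z\in\ZZ_p,\ 0\leq r<N\}
$$
is compact and consists of leading operators.

By Lemma~\ref{lem:key}, each $F_L$ with $L\in\cL$ is a nonzero polynomial on the affine space $N^-$, and its coefficients are linear in $L$. Lemma~\ref{lem:null}, applied to these $2N$ families, gives $g\in N^-$ with $F_L(g)\neq0$ for all $L\in\cL$. By compactness these values are bounded away from $0$.

For $n=\pm(Nj+r)$ with $0\leq r<N$, we have $t^{-j}h^n=T_\pm^jh^{\pm r}\pi_\pm+o(1)$ as $j\to+\infty$, since $h^{\pm1}$ has spectral radius less than $\rho$ on the other levels. Hence~\eqref{eq:liminf} holds, and Lemmas~\ref{lem:expanding} and~\ref{lem:uniform}$(ii)$ complete the proof.
\end{proof}

\section{The real case}\label{sec:real}

Now let $k=\RR$. Here the leading operators can fill out a torus of large dimension, so a measure estimate is not available. Instead we look for a rational choice of $y$ in Lemma~\ref{lem:key}.

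\subsection{Semisimple elements}

\begin{lemma}\label{lem:fixed}
Assume $\mathrm{(E)}$, and let $\bM$ be as in Lemma~\ref{lem:levi}. Every element of $M$ fixes a point of $Y=Mo$.
\end{lemma}

\begin{proof}
The compact manifold $Y$ is a flag manifold of $M$. It is paved by Bruhat cells, one through each point $wo$ with $w$ in the Weyl group of $\Phi_M$. The cell through $wo$ is $A$-equivariantly diffeomorphic to the sum of the spaces $\fg_\alpha$ with $\alpha\in\Phi_M$ positive and $\<\alpha,w\varphi^\vee\><0$. For such $\alpha$, the root $w^{-1}\alpha\in\Phi_M$ is not orthogonal to $\varphi$. It is not proportional to $\varphi$ either, since $\<\varphi,\nu\>>0$. So $\dim\fg_\alpha$ is even by (E).

Each $a\in A$ acts on $\fg_\alpha$ by a scalar. Hence all cells have even dimension and $a$ preserves their orientations. The Lefschetz number of $a$ on $Y$ is therefore the number of cells, which is positive. By Matsumoto's theorem \cite[Th\'eor\`eme~14.4]{BT}, the group $A$ meets every connected component of $M$. So every element of $M$ acts on $Y$ by a map homotopic to an element of $A$, and has a fixed point by the Lefschetz theorem.
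\end{proof}

\begin{prop}\label{prop:real}
If $\mathrm{(E)}$ holds, then every semisimple expanding element $h\in G$ is uniformly non-domestic.
\end{prop}

\begin{proof}
The operators $T_\pm=\rho^{-1}h^{\pm1}|_{V_\pm}$ are semisimple with eigenvalues of absolute value $1$, so they generate relatively compact groups. The closure $\cL$ of $\{T_\pm^n\pi_\pm\mid n\in\ZZ\}$ is thus a compact set of leading operators, and $\rho^{-n}h^{\pm n}=T_\pm^n\pi_\pm+o(1)$ as $n\to+\infty$. Lemma~\ref{lem:fixed} gives $y\in M$ with $y^{-1}hy\in P$. By Lemma~\ref{lem:key}, the element $g=yu$ of $G$ satisfies $F_L(g)\neq0$ for all $L\in\cL$. Hence~\eqref{eq:liminf} holds, and we conclude by Lemmas~\ref{lem:expanding} and~\ref{lem:uniform}$(ii)$.
\end{proof}

\subsection{Groups of type $\sA$}

To treat lattices that are not cocompact we must allow unipotent parts. In type $\sA$ this can be done in the natural module.

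\begin{prop}\label{prop:typeA}
Let $h$ be an element of $\PGL_m(\CC)$, $\PGL_m(\HH)$ or $\PU(r,s)$ such that $\<h\>$ is not relatively compact. Then $h$ is uniformly non-domestic.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:simplylaced} and Lemma~\ref{lem:uniform}$(ii)$, it suffices to verify~\eqref{eq:liminf}. Lift $h$ to a matrix $b$, unitary in the last case, and write $\|b\|$ for its norm on the natural module.

A point $go$ is given by a pair $(e,\xi)$ with $\xi(e)=0$. In the unitary case $e$ is isotropic and $\xi=(\,\cdot\,,e)$. The space $g\fg_\varphi$ consists of the maps $w\mapsto ec\,\xi(w)$, with $c$ in $\CC$, $\HH$ or $i\RR$ respectively. Up to a constant, $gf$ is the $d$th exterior power of the map $Z\mapsto\xi(Ze)$ on $\fg$. Therefore, for constants $C_1,C_2>0$,
\begin{equation}\label{eq:typeA}
|F_{h^n}(g)|=C_1\big(|\xi(b^ne)|\,|\xi(b^{-n}e)|\big)^d,\qquad\|h^n\|\leq C_2\big(\|b^n\|\,\|b^{-n}\|\big)^d .
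\end{equation}
So it is enough to find $(e,\xi)$ with $|\xi(b^ne)|\geq\epsilon\|b^n\|$ for all large $|n|$.

\smallskip
\noindent\textit{Case 1: the linear groups.} Over both $\CC$ and $\HH$, the matrix $b$ is conjugate to a complex Jordan matrix. Let $W_+$ be a largest Jordan block among those whose eigenvalue has the greatest modulus, and define $W_-$ in the same way for the least modulus. If all eigenvalues have the same modulus, take $W_+=W_-$. This block then has size at least $2$, because $\<h\>$ is not relatively compact.

Let $e_\pm$ be the last vector of the Jordan basis of $W_\pm$, and let $w_\pm$ be the eigenvector in that basis. Put $e=e_++e_-$ if the blocks are distinct, and $e=e_+$ otherwise. Neither $w_+$ nor $w_-$ is a multiple of $e$, so there is a form $\xi$ with $\xi(e)=0$ and $\xi(w_\pm)\neq0$. If $W_\pm$ has size $\delta+1$ and eigenvalue $\mu$, then as $n\to\pm\infty$ the dominant term of $\xi(b^ne)$ is $\xi(w_\pm)\binom{n}{\delta}\mu^{n-\delta}$. This has the same order of magnitude as $\|b^n\|$.

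\smallskip
\noindent\textit{Case 2: the unitary groups.} As $b^{-n}$ is the adjoint of $b^n$, we need only consider $n\to+\infty$. Write $b=b_s\exp(Z)$, where $Z$ is nilpotent, skew-adjoint, and commutes with the semisimple part $b_s$. Let $W_\mu$ denote the eigenspaces of $b_s$. Choose $\mu$ of greatest modulus, and subject to this choose $\mu$ and $\delta$ with $Z^\delta W_\mu\neq0$ and $\delta$ as large as possible. Then $\|b^n\|$ has order $n^\delta|\mu|^n$.

If $|\mu|>1$, then $W_\mu$ and $W_{1/\bar\mu}$ are totally isotropic and in duality. Choose $e_+\in W_\mu$ and $e_-\in W_{1/\bar\mu}$ with $(Z^\delta e_+,e_-)\neq0$, and rescale $e_-$ so that $\mathrm{Re}(e_+,e_-)=0$. Then $e=e_++e_-$ is isotropic, and the dominant term of $(b^ne,e)$ is $\mu^nn^\delta(Z^\delta e_+,e_-)/\delta!$.

If $|\mu|=1$, then $\delta\geq1$ and $W_\mu$ is nondegenerate. A nonzero sesquilinear form over $\CC$ is nonzero somewhere on the diagonal, so there is $e_0\in W_\mu$ with $\kappa=(Z^\delta e_0,e_0)\neq0$. Put $e=e_0+cZ^\delta e_0$ with $c\in\CC$. Since $Z^{2\delta}e_0=0$, we have $(e,e)=(e_0,e_0)+2\mathrm{Re}(c\kappa)$ and $(Z^\delta e,e)=\kappa$. Choose $c$ so that $e$ is isotropic. The dominant term of $(b^ne,e)$ is then $\mu^nn^\delta\kappa/\delta!$.
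\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By Proposition~\ref{prop:pingpong} it suffices to show that every nontrivial $h\in\Gamma$ is uniformly non-domestic. (Note that $\PU(r,s)$ has finite index in the group of real points of the corresponding adjoint group.) If $h$ has finite order then we are in the setting of Theorem~\ref{thm:all}, and Proposition~\ref{prop:simplylaced} and Lemma~\ref{lem:uniform}$(ii)$ apply.

Suppose that $h$ has infinite order. As $\Gamma$ is discrete, $\<h\>$ is not relatively compact. Proposition~\ref{prop:typeA} deals with the groups of Theorem~\ref{thm:all}$(i)$. For the others, recall that the adjoint representation of $\bG$ is a closed embedding.

If $k$ is non-archimedean, an operator whose eigenvalues all have absolute value $1$ generates a relatively compact group. So $h$ is expanding, and Proposition~\ref{prop:nonarch} applies. In the setting of Theorem~\ref{thm:tf}$(ii)$, the element $h$ is semisimple, because elements of a cocompact lattice have closed conjugacy classes in $G$ (see~\cite{Rag}). Again $h$ is expanding, and Proposition~\ref{prop:real} applies.
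\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:all} and~\ref{thm:tf}]
Let $h_1,h_2,\ldots$ list the nontrivial elements of the countably infinite group $\Gamma$, and let $h_0=h_1$. Put $a_i=\gamma_ih_i\gamma_i^{-1}$, with $\gamma_i$ as in Theorem~\ref{thm:free}. The subgroup $H=\<a_i\mid i\geq1\>$ meets every conjugacy class of $\Gamma$. It is proper, since $\<a_0,H\>=\<a_0\>*H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SL}]
The set $S$ consists of one place, and the completion $K$ at this place is $\CC$ or has positive characteristic. The group $\SL_m(\cO)$ is a lattice in $\SL_m(K)$ (see \cite[Chapter~I]{Mar}). The map $\SL_m(K)\to\PGL_m(K)$ is proper with cocompact image, so it sends $\SL_m(\cO)$ to a lattice. By Theorem~\ref{thm:all} this lattice has a proper subgroup meeting every conjugacy class. The preimage of that subgroup in $\SL_m(\cO)$ has the same two properties.
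\end{proof}

We end with two remarks on the hypotheses.

\begin{remark}\label{rem:Z}
Let $b\in\SL_3(\ZZ)$ be the companion matrix of $x^3-x-1$. It has a real eigenvalue $\lambda>1$ and two complex eigenvalues $\mu,\bar\mu$, and $\mu/\bar\mu$ is not a root of unity. For real $e$ and $\xi$ we have $\xi(b^{-n}e)=\mathrm{Re}(c\mu^{-n})+O(\lambda^{-n})$ as $n\to+\infty$, for some $c\in\CC$. Hence $\liminf|\xi(b^{-n}e)|/\|b^{-n}\|=0$. By the real analogue of~\eqref{eq:typeA}, the element $b$ is not uniformly non-domestic in $\PGL_3(\RR)$, although it is so in $\PGL_3(\CC)$. The conclusion of Lemma~\ref{lem:fixed} fails, because $b$ acts on the relevant residue, a real projective line, by an irrational rotation. Thus Proposition~\ref{prop:pingpong} cannot decide the question for $\SL_3(\ZZ)$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:free} can fail when the type is not simply laced and $\Gamma$ has torsion. Let $q$ be odd and $m\geq2$, and let $s\in\mathsf{Sp}_{2m}(\FF_q[t])$ be a non-central involution. Then $(e,se)=0$ for every vector $e$, so $s$ is polar domestic. Consequently each transvection $u$ commutes with $sus^{-1}$, and the same holds for all conjugates of $s$. No conjugates of $s$ and $u$ generate their free product, even modulo the centre.
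\end{remark}

\end{document}
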